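\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\cG}{\mathcal G}
\newcommand{\cW}{\mathcal W}
\newcommand{\cS}{\mathcal S}
\newcommand{\cA}{\mathcal A}
\newcommand{\cV}{\mathcal V}
\newcommand{\cH}{\mathcal H}
\newcommand{\one}{\mathbf 1}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{Discrete spectrum and convergent operator product expansion\\ in the critical long-range Ising model}
\author{Claude}
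\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For the Ising model on $\Z^2$ and $\Z^3$ with couplings $|x-y|^{-d-\alpha}$ and $\alpha$ slightly larger than $d/2$, we prove that the critical scaling limit is a non-Gaussian unitary conformal field theory in the sense of the conformal bootstrap. We construct its primary fields, show that only finitely many of them have dimension below any given bound, and prove that the operator product expansion converges. The method is a renormalisation flow that stays within the class of ferromagnets, so that correlation inequalities replace cluster expansions.
\end{abstract}

\section{Introduction}
\subsection{Definitions and main result}

A critical ferromagnet is expected to be described by a conformal field theory. This prediction says more than that spin correlations are conformally covariant. It asserts that the spin generates a discrete family of local fields, and that every product of fields is a convergent series of single fields. These are the assumptions of the conformal bootstrap, see \cite{KQR}. In this article we derive them from a lattice model.

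Let $d\in\{2,3\}$, let $|\cdot|$ be the Euclidean norm, and set $J_{x,y}=|x-y|^{-d-\alpha}$ for $x\ne y$. On a finite set $\Lambda\subset\Z^d$, the Ising model gives $\sigma\in\{\pm1\}^\Lambda$ a probability proportional to
\[
\exp\Big(\beta\sum_{\{x,y\}\subset\Lambda}J_{x,y}\sigma_x\sigma_y\Big).
\]
We write $\la\cdot\ra_\beta$ for the limit $\Lambda\uparrow\Z^d$, $\beta_c$ for the critical point, and
\[
\Delta:=(d-\alpha)/2 .
\]

Consider a family of \emph{primary fields} $O_i$, each with a dimension $\Delta_i\ge0$ and a finite-dimensional orthogonal representation $\pi_i$ of $O(d)$. Suppose that we are given correlation functions $\la O_{i_1}(x_1)\cdots O_{i_n}(x_n)\ra$, smooth at distinct points and symmetric under permutations of the factors. A \emph{field} is a finite linear combination of components of primary fields and of their derivatives; a derivative raises the dimension by one. An \emph{insertion} is a finite linear combination of products of fields at distinct points. We call these data a \emph{unitary conformal field theory} if the following hold.
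\begin{enumerate}[label=\textbf{C\arabic*},noitemsep]
\item\label{C1} (Covariance.) Let $g$ be a M\"obius map with no pole at the points involved, and write $g'(x)=\Omega(x)U(x)$ with $\Omega>0$ and $U\in O(d)$. Correlation functions are unchanged when each $O_i(x)$ is replaced by $\Omega(x)^{\Delta_i}\pi_i(U(x))^{-1}O_i(g(x))$.
\item\label{C2} (Unitarity.) If $\theta$ is the reflection in a hyperplane or a sphere, then $\la Y\,\theta Y\ra\ge0$ for every insertion $Y$ lying strictly on one side and avoiding the pole of $\theta$.
\item\label{C3} (Discrete spectrum.) For every $E$, only finitely many $i$ satisfy $\Delta_i\le E$.
\item\label{C4} (Operator product expansion.) For every insertion $Y$ in an open ball with centre $x$, there are fields $O^Y_\lambda$ of dimension $\lambda$ such that
\[
\la Y\,Y'\ra=\sum_\lambda\la O^Y_\lambda(x)\,Y'\ra
\]
for every insertion $Y'$ outside the closed ball. The series converges absolutely.
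\end{enumerate}

\begin{theorem}\label{thm:main}
Let $d\in\{2,3\}$. There is $\varepsilon>0$ with the following property. For every $\alpha\in(d/2,d/2+\varepsilon)$ there is a unitary conformal field theory, with a scalar primary field $\sigma$ of dimension $\Delta$, such that for every $n$ and all distinct $x_1,\dots,x_n\in\R^d$,
\begin{equation}\label{eq:main}
\lim_{L\to\infty}L^{n\Delta}\la\sigma_{\lfloor Lx_1\rfloor}\cdots\sigma_{\lfloor Lx_n\rfloor}\ra_{\beta_c}=\la\sigma(x_1)\cdots\sigma(x_n)\ra .
\end{equation}
The two-point function of $\sigma$ is positive, and its four-point function does not satisfy Wick's rule.
\end{theorem}

\begin{remark}
The number $\varepsilon$ comes from compactness arguments and is not explicit. The conclusion is expected for all $\alpha$ up to the crossover to short-range behaviour; we do not prove this.
\end{remark}

The non-Gaussian behaviour for $\alpha>d/2$ was predicted in \cite{FMN}. For $\alpha\le d/2$ the model has mean-field or Gaussian behaviour \cite{AF,CS,Panis}. For weakly coupled $\varphi^4$ models with $\alpha$ slightly above $d/2$, a renormalisation group fixed point was constructed in \cite{BMS}, critical exponents were computed to first order in \cite{Slade}, and the decay of the critical two-point function was obtained in \cite{LSW}. Conformal invariance was derived to all orders of perturbation theory in \cite{PRRZ}. Conformal invariance and the operator product expansion are among the problems posed in \cite{Abd}. A related non-unitary fermionic model is treated in \cite{GMR}. For the nearest-neighbour planar model, conformal covariance of spin correlations is proved in \cite{CHI} by means of exact solvability.

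Our proof adds the couplings to the model scale by scale, as Hutchcroft \cite{Hut} does for long-range percolation. The magnetisation in an external field then solves a Polchinski equation \cite{Pol}. We control this equation at large fields by the inequality of Ding, Song and Sun \cite{DSS}; Bauerschmidt and Dagallier \cite{BD} combined these two tools to prove log-Sobolev inequalities. The main new point is that the linearised flow is quasi-compact, with an essential spectral radius as small as we wish. This gives both the convergence of the flow and the discreteness of the spectrum. Three further ideas are borrowed. The reflection argument in Lemma~\ref{lem:fold} adapts \cite{DCP}. The passage from scale invariance to conformal invariance implements a criterion of \cite{DTW}. The Hilbert space argument for the convergence of the expansion goes back to \cite{Mack}.

\subsection{Applications to the random-cluster model and the bootstrap}

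Let $\mu_{\beta,2}$ be the random-cluster measure with cluster weight $q=2$ coupled to $\la\cdot\ra_\beta$, so that $\mu_{\beta,2}(0\leftrightarrow x)=\la\sigma_0\sigma_x\ra_\beta$. For $\beta<\beta_c$, this probability is asymptotic to $\beta\chi(\beta)^2J_{0,x}$, where $\chi(\beta)$ is the susceptibility. This is due to Newman and Spohn \cite{NS}, and Aoun \cite{Aoun} proved the corresponding statement for all $q\ge1$. The case $n=2$ of Theorem~\ref{thm:main} gives the asymptotics at the critical point.

\begin{corollary}
For $d$ and $\alpha$ as in Theorem~\ref{thm:main}, there is $c_\alpha>0$ such that
\[
\mu_{\beta_c,2}(0\leftrightarrow x)=c_\alpha|x|^{\alpha-d}(1+o(1))\qquad\text{as }|x|\to\infty .
\]
\end{corollary}

Here we used that the convergence in \eqref{eq:main} is locally uniform, as the proof shows. Applying \ref{C4} to the four-point function of $\sigma$ in two channels gives a solution of the crossing equation with discrete spectrum and non-negative coefficients. It differs from the generalised free solution with the same $\Delta$.

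\subsection{Background}

Below, $K$ denotes non-negative pair couplings into which $\beta$ is absorbed. We write $G_K$ for the two-point function and $u_n$ for the Ursell functions (joint cumulants), both in zero field. Griffiths' inequalities are used without comment. Recall that $\chi(\beta)<\infty$ for $\beta<\beta_c$ \cite{ABF}, that $\chi(\beta_c)=\infty$, and that correlations are bounded by the sum over pairings in Wick's rule \cite{Aiz}.

\medbreak\noindent\textbf{Ursell functions.} The quantity $(-1)^{n-1}u_{2n}$ is non-negative \cite{Shl} and non-decreasing in every coupling \cite{CJN}. By the Lee--Yang theorem, the cumulants of a sum of spins satisfy $|\kappa_{2n}|\le C_n|\kappa_4|^{n/2}$ for $n\ge2$ \cite{New}.

\medbreak\noindent\textbf{Covariance bound.} For every real external field $h$, the FKG inequality and \cite{DSS} give
\begin{equation}\label{eq:DSS}
0\le\la\sigma_x;\sigma_y\ra_h\le G_K(x,y).
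\end{equation}
If flipping $\sigma_y$ changes a real function $F$ by at most $2c_y$, then $\sum_yc_y\sigma_y\pm F$ is increasing, so $|\la\sigma_x;F\ra_h|\le\sum_yc_yG_K(x,y)$.

\medbreak\noindent\textbf{Simon--Lieb inequality.} We use the following matrix form of \cite{Lieb}: if $0\le K'\le K$, then
\begin{equation}\label{eq:SL}
G_K\le G_{K'}+G_{K'}(K-K')G_K .
\end{equation}
To see this, take independent copies $\sigma,\sigma'$ with couplings $K,K'$, and expand their joint weight in the factors $e^{K'_{xy}(\sigma_x\sigma_y+\sigma'_x\sigma'_y)}-1$. The product $\sigma\sigma'$ is constant on the resulting cluster $C$ of a point $a$. So only terms with $b\notin C$ contribute to $\la\sigma_a\sigma_b-\sigma'_a\sigma'_b\ra$. Flipping $\sigma'$ on $C$ removes $\sigma'_a\sigma'_b$. Flipping $\sigma$ on $C$ replaces $e^W$ by $\sinh W$, where $W=\sum_{x\in C,y\notin C}(K-K')_{xy}\sigma_x\sigma_y$. Coefficientwise $\sinh W\le W\cosh W$, which may be turned back into $We^W$. Finally replace $\sigma_a\sigma_x$ by $\sigma'_a\sigma'_x$ and drop the constraints on $C$.

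For translation-invariant couplings and an $\ell^1$ norm with submultiplicative weight, it follows that $\|G_K\|^{-1}\ge\|G_{K'}\|^{-1}-\|K-K'\|$.

\medbreak\noindent\textbf{Monotonicity in space.} Suppose that $K$ is a decreasing function of the Euclidean distance. Then $G_K(0,x)$ is non-increasing in $|x_1|$, and $G_K(0,x)\le G_K(0,y)$ whenever $|x|_\infty\ge d|y|_\infty$ \cite{Heg,MMS}.

\medbreak\noindent\textbf{Infrared bound.} The function $|x|^{-d-\alpha}$ is a positive mixture of massive Green functions of $\R^d$, so the model is reflection positive \cite{FILS}. Consequently, for $\beta\le\beta_c$ and uniformly for $\alpha$ near $d/2$ (see \cite{AF,Panis}),
\begin{equation}\label{eq:IR}
\la\sigma_0\sigma_x\ra_\beta\le C|x|^{\alpha-d}.
\end{equation}
This implies $\beta_c(\alpha)\downarrow\beta_c(d/2)$ as $\alpha\downarrow d/2$. Indeed, for $\beta$ below the limit, \eqref{eq:IR} passes to $\alpha=d/2$ by monotone convergence, and absence of long-range order forces $\beta\le\beta_c(d/2)$ \cite{ADS}.

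\medbreak
The last input is Panis's extension of the triviality theorem of \cite{ADC}. We use its general version for reflection positive interactions in dimensions $d\le3$.

\begin{theorem}[\cite{Panis}]
Let $\alpha=d/2$, $G(x)=\la\sigma_0\sigma_x\ra_{\beta_c}$ and $\mathsf B_L=\sum_{|x|_\infty\le L}G(x)^2$. There is a positive function $\psi$, tending to infinity at infinity, such that for points at mutual distance at least $L$,
\[
|u_4(x_1,\dots,x_4)|\le\frac{C}{\psi(\mathsf B_L)}\sum_y\prod_iG(x_i-y).
\]
\end{theorem}

We only need the consequence that, at $\alpha=d/2$ and $\beta=\beta_c$,
\begin{equation}\label{eq:triv}
\sum_{|x_1|,\dots,|x_4|\le L}|u_4(x_1,\dots,x_4)|=o(L^{3d}).
\end{equation}
If $\mathsf B_\infty=\infty$, this follows from \eqref{eq:IR}, since quadruples with two points closer than $\sqrt L$ are negligible. If $\mathsf B_\infty<\infty$, monotonicity gives $G(x)=o(|x|^{-d/2})$, and the usual tree diagram bound \cite{Aiz} suffices.

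\section{Proof of Theorem \ref{thm:main}}

Throughout, $d/2\le\alpha\le d/2+1/10$, so that $\alpha\le8/5$ and $\Delta\ge2/5$. Unless stated otherwise $\beta=\beta_c$. We write $R=e^t$ and $\tau_xh=h(x+\cdot)$. For a function $f$ of an external field we write $f(x,h)=f(\tau_xh)$, and $D$ denotes differentiation in $h$.

\subsection{The flow}

Set
\[
Q_t(x)=\frac{2\beta}{\Gamma((d+\alpha)/2)}\,R^{-d-\alpha}e^{-|x|^2/R^2},\qquad K_t=\int_{-\infty}^tQ_s\,ds ,
\]
so that $K_t\uparrow\beta J$. Let $\la\cdot\ra_{t,h}$ be the model with couplings $K_t$ and field $h$, and put $m_t(h)=\la\sigma_0\ra_{t,h}$. Differentiating in finite volume, we see that $f_t(h)=\la F\ra_{t,h}$ satisfies
\begin{equation}\label{eq:flow}
\partial_tf_t=\sum_{y,z}Q_t(y-z)\Big(\frac12\frac{\partial^2f_t}{\partial h_y\partial h_z}+m_t(z,h)\frac{\partial f_t}{\partial h_y}\Big).
\end{equation}

From now on $G=G_t$ and $u_n$ refer to the couplings $K_t$. For even $n$, define
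\[
\chi_n=\sum_{x_2,\dots,x_n}|u_n(0,x_2,\dots,x_n)|,\quad \chi=\chi_2,\quad g_n=R^{d-n(d-\Delta)}\chi_n,\quad a=\alpha^{-1}\hat Q_t(0)\chi,
\]
where the hat is the Fourier transform. The rescaled magnetisation is
\[
M_t(h)=R^{\Delta}m_t\big(R^{\Delta-d}h(\cdot/R)\big).
\]
We will show that the correlation length is of order $R$, in the sense that
\begin{equation}\label{eq:E}
\sum_xG_t(x)e^{\kappa|x|/R}\le C_0R^\alpha .
\end{equation}

\begin{lemma}\label{lem:loc}
Assume \eqref{eq:E} at some $t\ge0$. The following hold, with constants depending on $\kappa$ and $C_0$.
\begin{enumerate}[label=(\roman*),noitemsep]
\item Let $|f_i|\le1$ be supported in the unit cube centred at $z_i$. For every real $h$, the map $\lambda\mapsto M_t(h+\sum_{i\le n}\lambda_if_i)-M_t(h)$ is holomorphic on $|\Im\lambda|<c_n$ and bounded there by $C_n(1+|\lambda|)$. Moreover
\begin{equation}\label{eq:loc}
|D^nM_t(h)[f_1,\dots,f_n]|\le C_ne^{-\kappa\max_i|z_i|/2}.
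\end{equation}
\item Tuples of diameter larger than $NR$ contribute at most $C_ne^{-cN}$ to $g_n$, and $g_{2n}\le C_ng_4^{n/2-1/4}$ for $n\ge3$.
\end{enumerate}
\end{lemma}

\begin{proof}
Work first in finite volume, and put $X_i=R^{\Delta-d}\sum_xf_i(x/R)\sigma_x$. By \eqref{eq:DSS}, in every real field, $\operatorname{Var}X_i\le C$ and $R^\Delta|\la\sigma_0;X_i\ra|\le Ce^{-\kappa|z_i|}$. Adding the imaginary field $i\sum b_jf_j$ changes $M_t$ by
\[
R^\Delta\la\sigma_0;e^{ib\cdot X}\ra/\la e^{ib\cdot X}\ra .
\]
For small $b$ the denominator has modulus at least $1/2$, and the covariance bound controls the numerator. This proves holomorphy, and Cauchy's estimate bounds all derivatives of order at least one, uniformly on $\R^n$. If $|z_1|$ is maximal, apply the Landau--Kolmogorov inequality $\|\nabla^{n-1}v\|_\infty^2\le C\|v\|_\infty\|\nabla^{2n-2}v\|_\infty$ to $v=\partial_{\lambda_1}M_t$ to get \eqref{eq:loc}.

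Spins outside $\Lambda$ act as a field on $\Lambda$. By \eqref{eq:DSS}, they change $m_t$ by at most $\sum_{x\in\Lambda,y\notin\Lambda}G_t(x)K_t(x-y)$, which tends to $0$. So the infinite-volume limit exists and satisfies (i).

Since $u_n$ has constant sign, \eqref{eq:loc} at $h=0$ gives the first part of (ii). The Lee--Yang bound for the total spin in a box of side $NR$ then gives
\[
N^d(g_{2n}-Ce^{-cN})\le C(N^dg_4)^{n/2}.
\]
Take $N=C\log(2+1/g_4)$.
\end{proof}

The proof of (i) applies to any local observable, so under \eqref{eq:E} equation \eqref{eq:flow} holds in infinite volume.

Let $A(x)$ and $B(x)$ be the sums of $|u_4(0,x,\cdot,\cdot)|$ and of $u_6(0,x,\cdot,\cdot,\cdot,\cdot)$ over the free variables. Differentiating \eqref{eq:flow} at $h=0$ gives
\begin{equation}\label{eq:hier}
\begin{aligned}
\partial_t\hat G&=\hat Q\hat G^2-\mathcal E_2,\\
\partial_t\hat A&=(2\hat Q\hat G+2\alpha a)\hat A-\mathcal E_4,\\
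\partial_t\hat B&=(2\hat Q\hat G+4\alpha a)\hat B+6\hat Q\hat A^2+4\hat Q(0)\hat A(0)\hat A-\mathcal E_6,\\
\partial_t\chi_8&\le8\alpha a\chi_8+56\hat Q(0)\chi_4\chi_6 .
\end{aligned}
\end{equation}
By the signs of the Ursell functions, $\mathcal E_n$ is the Fourier transform of a non-negative function. Its mass is at most $CR^{-d-\alpha}\chi_{n+2}$, and
\[
\mathcal E_2(0)=\tfrac12\sum QA,\qquad\mathcal E_4(0)=\tfrac12\sum QB .
\]
In integrated form, these relations pass to infinite volume by monotone convergence. Put $\vartheta=\mathcal E_2(0)/\chi\le Cg_4/g_2$ and $g=g_4/g_2^4$. Then
\begin{gather}
\dot a/a=\alpha(a-1)-\vartheta+O(1/R),\qquad \dot g_4/g_4\le4\alpha(a-1)+2\alpha-d,\label{eq:a}\\
\dot g/g=2\alpha-d-\frac{\sum QB}{2\chi_4}+\frac{2\sum QA}{\chi}.\label{eq:g}
\end{gather}
At $\beta_c$ we also have $a\ge1-C/R$, since otherwise \eqref{eq:SL} would give $\chi(\beta_c)<\infty$.

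\subsection{Weak coupling}

\begin{lemma}\label{lem:fold}
Let $\alpha=d/2$, $\beta\in[\beta_c/2,\beta_c]$ and $t\ge0$. If $a\le2$, then \eqref{eq:E} holds with constants depending only on $d$.
\end{lemma}

\begin{proof}
Let $\bar x$ be the reflection of $x$ in $\{x_1=n+\frac12\}$. Consider a finite symmetric volume whose left half is $\Lambda\ni0$. For $x,y\in\Lambda$, put $\sigma'_x=\sigma_{\bar x}$ and $\bar K_{xy}=K_t(x-\bar y)$. The Boltzmann weight is proportional to $\prod(1+\phi_{xy})\prod(1+\psi_{xy})$, where
\[
1+\phi_{xy}=e^{(K-\bar K)_{xy}(\sigma_x\sigma_y+\sigma'_x\sigma'_y)},\qquad
1+\psi_{xy}=e^{\bar K_{xy}(\sigma_x+\sigma'_x)(\sigma_y+\sigma'_y)} .
\]
The products run over pairs in $\Lambda$; the second also includes $x=y$, with half the exponent. All $\phi_{xy}$ and $\psi_{xy}$ are polynomials in the spins with non-negative coefficients. Expanding and summing over the spins therefore defines a probability measure on the sets of chosen $\phi$-edges and $\psi$-edges.

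Let $S$ be the union of the $\phi$-clusters that meet no $\psi$-edge. In a non-zero term, $\sigma\sigma'$ is constant on $\phi$-clusters and equals $1$ outside $S$. Given $S$, the sum inside $S$ describes two independent models with couplings $K-\bar K$. Let $G_S$ be their two-point function, set to $0$ outside $S$. Then
\[
\mathbb P(y\notin S)=G(y,\bar y),\qquad \E[G_S(0,x)]=G(0,x)-G(0,\bar x).
\]
If we fix the cluster of $x\in S$, the remaining sum is the same expansion in a smaller symmetric volume. Hence
\[
\E[G_S(0,x)\one_{y\notin S}]\le\big(G(0,x)-G(0,\bar x)\big)G(y,\bar y).
\]
On $\{0\in S\}$, apply \eqref{eq:SL} with $K'=(K-\bar K)\one_{S\times S}$. Taking expectations and then the infinite-volume limit, we get for $z_1>n$
\begin{equation}\label{eq:fold}
(1-G(\bar0))G(z)\le\sum_y\Psi(y)G(z-y),\qquad\Psi(y)=\sum_{x_1\le n}\big(G(x)-G(\bar x)\big)b(x,y).
\end{equation}
Here $b(x,y)=K_t(x-y)G(y-\bar y)+K_t(x-\bar y)$ if $y_1\le n$, and $b(x,y)=K_t(x-y)$ otherwise, with $K_t(0):=0$.

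Put $b_j=\min(j^{-\alpha},R^\alpha j^{-d})$. By \eqref{eq:IR}, monotonicity and $\chi\le CR^\alpha$, we have $G(je_1)\le Cb_j$. Also $\sum_{|u|\ge j/2}K_t(u)e^{|u|/R}\le Cb_j$. Let $R\le N\le n<2N$ and $\gamma(j)=\sum_{x_1=j}G(x)$. Writing $x_1=n+1-j$, we obtain
\[
\sum_y\Psi(y)e^{(y_1)_+/N}\le C\sum_{j\ge1}\big(\gamma(n+1-j)-\gamma(n+j)\big)b_j .
\]
Average over $n$. For $j\le N/2$ the sum over $n$ telescopes, and $\gamma(i)\le\chi/i$. So the average is at most
\[
C\chi N^{-2}\sum_{j\le N}jb_j+C\chi b_N\le CR/N .
\]
Take $N=\lceil C'R\rceil$ with $C'$ large. For some $n$, the weighted mass of $\Psi$ is then at most $1/4$, and $G(\bar 0)\le1/2$. Multiply \eqref{eq:fold} by $\min(e^{(z_1)_+/N},\ell)$, sum over $z$, and let $\ell\to\infty$. This gives $\sum_zG(z)e^{z_1/N}\le2e^2\chi$, and lattice symmetry gives \eqref{eq:E}.
\end{proof}

The \emph{Gaussian flow} is defined at $\alpha=d/2$ by $m^{\rm G}_t(h)=\int h\,dG^{\rm G}_t$, where, with continuum Fourier transforms,
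\begin{equation}\label{eq:gauss}
\hat G^{\rm G}_t(\xi)^{-1}=\alpha^{-1}\hat Q_t(0)+\int_{-\infty}^t\big(\hat Q_s(0)-\hat Q_s(\xi)\big)ds .
\end{equation}
It satisfies $\partial_t\hat G^{\rm G}=\hat Q(\hat G^{\rm G})^2$ and $\hat G_t^{\rm G}(\xi)=R^\alpha\hat G^{\rm G}_0(R\xi)>0$. Put $M^{\rm G}=m^{\rm G}_0$ and
\[
w(x)=\exp(|x|^{1/2}).
\]

\begin{proposition}\label{prop:weak}
For $\alpha>d/2$ close to $d/2$ there is $t_*(\alpha)\ge0$ such that \eqref{eq:E} holds for $t\ge t_*$, with constants depending only on $d$, and $\inf_{t\ge t_*}g_4>0$. Moreover, for every continuous $h$ bounded by a power of $w$,
\[
\sup_{t\ge t_*}\big(|a-1|+|M_t(h)-M^{\rm G}(h)|\big)\longrightarrow0\qquad\text{as }\alpha\downarrow d/2 .
\]
\end{proposition}

\begin{proof}
Let $\eta>0$ be small. Constants do not depend on $\eta$.

\emph{Step 1: an initial scale.} Let first $\alpha=d/2$ and $\beta\in[\beta_c/2,\beta_c]$. Lemmas~\ref{lem:fold} and~\ref{lem:loc}(ii), the monotonicity of $|u_4|$ and \eqref{eq:triv} show that $g_4\to0$ as $t\to\infty$, uniformly over the pairs $(\beta,t)$ with $a\le2$. By \eqref{eq:a}, after a time that does not depend on $\beta$, we have $\dot a>0$ whenever $a=1+\eta$. For $\beta<\beta_c$ we know that $a\to0$, so $a\le1+\eta$ after that time. Letting $\beta\uparrow\beta_c$, we find that at $\beta_c$ the bound \eqref{eq:E} holds for large $t$ and $g_4\to0$.

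Fix $t_0$ large, with $e^{-t_0}\le\eta^3$. As $\alpha\downarrow d/2$, the critical couplings $K_{t_0}$ converge in exponentially weighted $\ell^1$. By \eqref{eq:SL}, the left side of \eqref{eq:E} is upper semicontinuous in this limit. So is $|u_4|$ pointwise, because the four-point function is lower semicontinuous. By Lemma~\ref{lem:loc}(ii), there is therefore $\varepsilon(\eta)\le\eta^2$ such that, for $\alpha\le d/2+\varepsilon(\eta)$, both \eqref{eq:E} and $g_4\le\eta^3$ hold at time $t_0$.

\emph{Step 2: while $g_4$ stays below a small constant, $a\le C$ and \eqref{eq:E} holds.} Put $\chi^\mu=\sum G(x)\cosh(\mu x_1)$ and $z=1/\chi-1/\chi^\mu$. Since $\cosh\ge1$, \eqref{eq:hier} gives $\dot\chi^\mu\le\hat Q(i\mu e_1)(\chi^\mu)^2-\vartheta\chi$. Hence, for $\mu R\le\kappa/2$ and while $\chi^\mu$ is finite,
\[
\dot z\le C\mu^2R^{2-\alpha}+2\vartheta z .
\]
As $2\vartheta\le1/5$ and $2-\alpha\ge2/5$, the bound $z\le C\mu^2R^{2-\alpha}$ propagates from $t_0$.

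Given $t$ with $\chi(t)<\infty$, take $\mu=c/(R\sqrt a)$. Then $z\le1/(2\chi)$ on $[t_0,t]$. Since $1/\chi^\mu$ is continuous by \eqref{eq:SL}, we get $\chi^\mu\le2\chi$. Thus half of the mass of $G_t$ lies within distance $CR\sqrt a$, and \eqref{eq:IR} gives $aR^\alpha\le C(R\sqrt a)^\alpha$. Therefore $a\le C$. In particular $\chi$ stays finite and \eqref{eq:E} holds.

\emph{Step 3: if $g\le\eta$ on $[t_0,t]$, then $a(t)\le1+C\eta$.} Suppose that $a(t)-1\ge C'\eta$. As long as the last two terms of the first equation in \eqref{eq:a} total at most $\alpha(a-1)/2$ in absolute value, we have
\[
\dot a\ge\alpha(a-1)/2,\qquad \dot g_4/g_4\le10\dot a .
\]
Since $a\le C$ by Step 2, $g_4$ then stays below $C''\eta$, with $C''$ independent of $C'$. For $C'$ large the condition therefore persists, and $a$ grows without bound. This contradicts Step 2.

\emph{Step 4: for small $\eta$, $g$ never reaches $\eta$.} Otherwise take a sequence $\eta\to0$ with first hitting times $T$. On $[t_0,T]$ we have $|a-1|\le C\eta$, so $T-t_0\ge c/\eta$ by \eqref{eq:a}. Put $g_4'=R^{-d-2\alpha-2}\sum|x|^2A(x)$. By \eqref{eq:hier},
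\[
\dot g_6\le-cg_6+Cg_4^2,\qquad\dot g_8\le-cg_8+Cg_4g_6,\qquad\dot g_4'\le-cg'_4+Cg_4 .
\]
Lemma~\ref{lem:loc}(ii) bounds the initial values. Hence $g_6\le C\eta^2$, $g_8\le C\eta^3$ and $g'_4\le C\eta$ on $[t_0,T]$.

Rescale so that $T$ becomes time $0$. For each $\xi$, the functions $\hat G$, $\hat A/\eta$ and $\hat B/\eta^2$ have subsequential limits on $(-\infty,0]$, which we denote by $\hat G,\hat A,\hat B$. They solve \eqref{eq:hier} with $\alpha=d/2$, $a=1$ and no error terms. We identify them by letting $t\to-\infty$.
\begin{itemize}[noitemsep]
\item By \eqref{eq:E}, $1/\hat G(\xi)-1/\hat G(0)=O(e^{(2-\alpha)t})$. Hence $\hat G=\hat G^{\rm G}$.
\item The ratio $\hat A/(\hat G^2\chi^2)$ is constant in time. It equals $1$ at $\xi=0$, and it is $1+O(e^{2t})$ at every $\xi$ by the bound on $g_4'$. Hence $\hat A=\hat G^2\chi^2$.
\item The quantity $\hat B/(\hat G^2\chi^4)-6\hat G-4\chi$ is then constant in time. It is $O(e^{\alpha t})$ by the bound on $g_6$, so it vanishes.
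\end{itemize}
Divide \eqref{eq:g} at time $T$ by $\eta$. The left side is non-negative, while the right side tends to
\[
\int\hat Q\hat G^2\Big(-\frac{6\hat G+4\chi}{2}+2\chi\Big)\frac{d\xi}{(2\pi)^d}=-3\int\hat Q\hat G^3\frac{d\xi}{(2\pi)^d}<0 .
\]
This is a contradiction.

\emph{Step 5: conclusion.} Let $\eta=\eta(\alpha)\to0$ slowly, and put $t_*=t_0+1/\eta$. The identification of $\hat G$ in Step 4 shows that $DM_t(0)\to G_0^{\rm G}$ weakly, uniformly in $t\ge t_*$. The higher Taylor coefficients of $M_t$ at $0$ tend to $0$ by Lemma~\ref{lem:loc}(ii). Vitali's theorem and Lemma~\ref{lem:loc}(i) give $M_t(h)\to M^{\rm G}(h)$ for compactly supported $h$, and \eqref{eq:loc} removes the restriction on the support. Finally $g>0$, and \eqref{eq:g} gives
\[
\dot g/g\ge2\alpha-d-Cg_6/g_4\ge2\alpha-d-Cg^{1/4}.
\]
So $g$ is bounded away from $0$ when $\alpha>d/2$.
\end{proof}

\subsection{Convergence to a fixed point}

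Let $X$ be the space of functions that are continuous on $\{z\in\mathbb C^d:|\Im z|\le1\}$, holomorphic inside, real on $\R^d$, and $o(w(\Re z))$ at infinity. Its norm is $\|h\|=\sup|h(z)|/w(\Re z)$. Trigonometric polynomials are dense in $X$: multiply by a wide Gaussian, convolve with a narrow one, and take Riemann sums in the Fourier integral. Put
\[
S_th=R^{d-\Delta}h(R\,\cdot),\qquad X_t=S_t^{-1}X,
\]
so that $X_t\subset X_s$ for $s\le t$. For a function $f_t$ on $X_t$, put $\bar f_t=f_t\circ S_t^{-1}$. Thus $M_t=e^{\Delta t}\bar m_t$. For functions on $X$ we use the norms
\[
[f]_{j}=\sup_h\frac{\|D^jf(h)\|}{(1+\|h\|)^p},\qquad\|f\|_{k,p}=\max_{j\le k}[f]_j .
\]

Call a family $(m_t)$ of odd functions \emph{admissible} if it satisfies \eqref{eq:loc} and $|Dm_t(h)[f]|\le\int|f|\,dG_t$. Here $G_t$ is a symmetric measure that satisfies \eqref{eq:E}, and $Q_t*G_t$ has mass at most $\rho:=\alpha+\Delta/2<2$. The lattice flow is admissible for $t\ge t_*$ and $\alpha$ close to $d/2$. So are its rescalings, its rotations and their pointwise limits. By \eqref{eq:loc}, all derivatives of order at least one of an admissible flow are bounded for each of the norms
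\[
|h|_n=\sup_{\R^d}|h|/w^n .
\]

Let $\zeta_t$ be the centred Gaussian field with covariance $Q_t$, and put
\[
\cG_tf=\tfrac12\E\,D^2f[\zeta_t,\zeta_t]+Df[Q_t*m_t(\cdot,h)],
\]
with convolution over $\R^d$. Equation \eqref{eq:flow} reads $\partial_tm=\cG m+e$, where $e$ is the error made in replacing the sum over $z$ by an integral. After rescaling, this sum has mesh $e^{-t}$. So \eqref{eq:loc} gives
\begin{equation}\label{eq:source}
\|e^{\Delta t}\bar e_t\|_{k,1}\le C_ke^{-t},
\end{equation}
and the same holds with $X$ replaced by any $X_u$. We call a sequence of sources \emph{negligible} if it tends to $0$ in all these norms, locally uniformly in time.

For admissible $m,\tilde m$ and $\iota\in\{0,1\}$, we study the linear equation
\begin{equation}\label{eq:lin}
\partial_tf_t=\cG_tf_t+\iota\,D\tilde m_t[Q_t*f_t(\cdot,h)]+e_t .
\end{equation}
The difference $\tilde m-m$ of two flows solves it with $\iota=1$. The case $\iota=0$ describes observables.

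For $h\in X_t$ and $s\le t$, let $H_s=H_{s,t}(h)\in X_t$ solve
\begin{equation}\label{eq:SDE}
H_s=h+\int_s^tQ_r*m_r(\cdot,H_r)\,dr+\Xi_{s,t},
\end{equation}
where $\Xi$ has independent centred Gaussian increments with covariance $\int_s^tQ_r\,dr$. The drift is Lipschitz, so the solution exists and is unique. Define operators $\mathcal T_s$ on functions of $x$ by $\mathcal T_t=\mathrm{Id}$ and
\[
-\partial_s\mathcal T_s\varphi=\iota\,\mathcal T_s\big(D\tilde m_s(\cdot,H_s)[Q_s*\varphi]\big).
\]
It\^o's formula, with $s$ decreasing, gives
\begin{equation}\label{eq:FK}
f_t(h)=\E\big[\mathcal T_sf_s(\cdot,H_s)\big](0)+\int_s^t\E\big[\mathcal T_re_r(\cdot,H_r)\big](0)\,dr .
\end{equation}

Let $\|h\|^+=\sup_{|\Im z|\le2}|h(z)|/w(\Re z)^{1/2}$. By Montel's theorem, sets that are bounded in this norm are relatively compact in $X$.

\begin{lemma}\label{lem:H}
Rescale so that $t=0$, and let $L=e^{-s}\ge4k^2$. For $j\le k$, unit vectors $f,f_i\in X$ and $y\in\R^d$,
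\begin{align*}
\|S_s\tau_yDH_s[f]\|^+&\le Cw(y)L^{-\Delta/2},&\|S_s\tau_yD^jH_s[f_1,\dots,f_j]\|^+&\le C_jw(y)^jL^{C_j},\\
|\mathcal T_s\varphi(0)|&\le C_nL^{2}|\varphi|_n,&|D^j\mathcal T_s[f_1,\dots,f_j]\varphi(0)|&\le C_{j,n,L}|\varphi|_n .
\end{align*}
Moreover $\|S_s\tau_yH_{s,0}(0)\|^+\le w(y)Z$, where $\|Z\|_{L^p}\le C_pL^d$.
\end{lemma}

\begin{proof}
For $r\le0$, the kernel $Q_r*G_r$ has exponential tails on the scale $e^r$. Hence $\int w^n\,Q_r*G_r\le\rho+C_ne^{r/2}$. Since $w$ is submultiplicative, Gronwall's lemma bounds $DH_r$ and $\mathcal T_r$, as operators for $|\cdot|_n$, by $C_ne^{-\rho r}$. Their higher derivatives solve the same linear equations with source terms controlled by \eqref{eq:loc}. Each direction $f_i$ costs one more power of $w$, and the bounds are polynomial in $L$.

For $|\Im z|\le2/L$ and $r\ge s$ we have $|Q_r(z)|\le e^4Q_r(\Re z)$. So \eqref{eq:SDE} extends the bounds on $H$ to this strip. Now use $w(x+y)^j\le w(y)^jw(Lx)^{1/2}$, and note that $S_s$ contributes the factor $L^{\Delta-d}$, while $\rho+\Delta-d=-\Delta/2$.

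Finally, $|m_r(\cdot,h)|\le G_r*|h|$. The same argument bounds $Z$ by the supremum over $r\geq s$ of the weighted norm of $\Xi_{r,0}$ on the strip. This is $O(L^{d-\Delta}\sqrt{\log L})$ in $L^p$.
\end{proof}

The same proof shows that $H_{s,t}\colon X_u\to X_{u'}$ is $C^k$, with bounded derivatives, whenever $u'\le s$ and $u'\le u-C_k$.

The next lemma is the source of compactness. It does not require the flow to be close to the Gaussian one.

\begin{lemma}\label{lem:comp}
Let $\lambda\ge0$. Choose $p$, then $k$, so that $p/5>\lambda+4$ and $(k-1)/5>dp+\lambda+4$, and then choose $T$ large. Let $f^n$ solve \eqref{eq:lin} on $[-T,0]$ with negligible sources; the flows and $\alpha$ may depend on $n$. Suppose that $\bar f^n_{-T}$ is bounded in $\|\cdot\|_{k,p}$ and tends to $0$ pointwise. Then $N_j(t):=\limsup_n[\bar f^n_t]_j$ satisfies
\[
N_j(0)\le e^{-(\lambda+1)T}N_j(-T)+C_T\sum_{i<j}N_i(-T),\qquad j\le k .
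\]
\end{lemma}

\begin{proof}
Put $L=e^T$. Differentiate \eqref{eq:FK} $j$ times, at points $h_n$ and in unit directions that nearly attain $[f^n_0]_j$. The source contributes $o(1)$. By Lemma~\ref{lem:H}, the terms with fewer than $j$ derivatives on $f^n_{-T}$ give the sum over $i<j$. The remaining term is $\E\,\mathcal T_{-T}\varphi_n(0)$, where
\[
\varphi_n(y)=D^jf^n_{-T}(\tau_yH)\big[\tau_yDH[f_1],\dots,\tau_yDH[f_j]\big].
\]
After division by $(1+\|h_n\|)^p$, it is at most
\begin{equation}\label{eq:diag}
CL^{2-j\Delta/2}\,\frac{\E(1+L^{-\Delta/2}\|h_n\|+Z)^p}{(1+\|h_n\|)^p}\,[\bar f^n_{-T}]_j ,
\end{equation}
with $C$ independent of $L$. Passing to a subsequence, we distinguish three cases.

If $j=k$, the prefactor in \eqref{eq:diag} is at most $CL^{2+dp-k\Delta/2}$. If $\|h_n\|\to\infty$, it is asymptotically at most $CL^{2-p\Delta/2}$. Both bounds are smaller than $L^{-\lambda-1}$ for large $L$.

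Suppose finally that $j<k$ and $h_n$ is bounded. By interpolation, $D^j\bar f^n_{-T}\to0$ uniformly on compact subsets of $X^{j+1}$. For bounded $y$ and $Z$, the rescaled arguments in $\varphi_n(y)$ are bounded in $\|\cdot\|^+$, so they lie in a compact set. Moreover $|\varphi_n(y)|\le Cw(y)^{p+j}(1+Z)^p$. Thus $\E|\varphi_n|_{p+j+1}\to0$, and the term tends to $0$.
\end{proof}

Fix $(k_0,p_0)$ as in Lemma~\ref{lem:comp} for $\lambda=2$, and write $\|\cdot\|_*=\|\cdot\|_{k_0,p_0}$.

\begin{lemma}\label{lem:liou}
Let $\alpha_n\downarrow d/2$, and let the flows $m^n,\tilde m^n$ converge to $m^{\rm G}$ as in Proposition~\ref{prop:weak}. Let $f^n$ solve \eqref{eq:lin}, with negligible sources, on intervals increasing to an interval that contains $(-\infty,0]$. Suppose that $\|f^n_0\|_*=1$, that $\|\bar f^n_t\|_*$ is locally uniformly bounded, and that
\[
\limsup_n\|\bar f^n_t\|_*\le Ce^{-\lambda t}\qquad(t\le0)
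\]
for some $\lambda\le2$. Then a subsequence converges pointwise to a non-zero family $f_t$ of polynomials in $h$. If $N$ is their maximal degree, then
\begin{equation}\label{eq:top}
D^Nf_t[e^{i\xi_1\cdot x},\dots,e^{i\xi_N\cdot x}]=P(\xi_1,\dots,\xi_N)\,\hat G_t^{\rm G}\Big(\sum_j\xi_j\Big)^\iota\prod_j\hat G_t^{\rm G}(\xi_j),
\end{equation}
where $P$ is a non-zero polynomial, independent of $t$, and
\begin{equation}\label{eq:count}
Nd/4+\deg P\le\lambda+\iota d/2 .
\end{equation}
\end{lemma}

\begin{proof}
The functions $f^n$ are equicontinuous in $h$, and in $t$ by \eqref{eq:lin}. So a subsequence converges pointwise, together with its directional derivatives of order less than $k_0$. The limit $f$ solves \eqref{eq:lin} for the Gaussian flow, with no source.

Suppose that $f=0$. Apply Lemma~\ref{lem:comp} on the intervals $[-(i+1)T,-iT]$. By induction on $j$, and because $e^{-3iT}N_j(-iT)\to0$, we get $N_j(-iT)=0$ for all $i$ and $j$. This contradicts $\|f^n_0\|_*=1$.

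For the Gaussian flow, $H$ is affine in $h$ and $\mathcal T$ does not depend on $h$. So \eqref{eq:diag} is the only term in the derivatives of \eqref{eq:FK}. Taking $j=k_0-1$ and $L\to\infty$ shows that $f_t$ is a polynomial.

Differentiate \eqref{eq:lin} $N$ times. The second-order term drops out, and we obtain a scalar linear differential equation for the left side of \eqref{eq:top}. Since $\partial_t\log\hat G^{\rm G}=\hat Q\hat G^{\rm G}$, its solution is \eqref{eq:top} for some function $P$. This function is non-zero because trigonometric polynomials are dense. It is smooth because $\xi\mapsto e^{i\xi\cdot x}$ is smooth into the complexification of $X$. Rescaling and using the growth bound, we find
\[
|\nabla^jP(\xi)|\le C_jR^{\,j+Nd/4-\iota d/2-\lambda}\qquad\text{for }|\xi|\le1/R,\ R\le1 .
\]
Letting $R\to0$ gives \eqref{eq:count}.
\end{proof}

By \emph{parity} we mean the map $h\mapsto h(-\,\cdot)$.

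\begin{proposition}\label{prop:conv}
For $\alpha$ close to $d/2$, $M_t$ converges in $\|\cdot\|_*$ to an $O(d)$-invariant limit $M_*$.
\end{proposition}

\begin{proof}
Let $\ell(M)=M(2\cdot\one)-2M(\one)$, where $\one$ is the constant field. For $u\ge0$ and $U\in O(d)$, put $\tilde M_t(h)=M_{t+u}(h\circ U)$ and $N(t)=\|\tilde M_t-M_t\|_*$. Note that $N$ is bounded. We claim that for $\alpha$ close to $d/2$ there is $C$ such that, for all $u$, $U$ and $t\ge t_*$,
\begin{equation}\label{eq:rigid}
N(t)\le C\big(|\ell(M_{t+u})-\ell(M_t)|+e^{-(t-t_*)/4}\big).
\end{equation}

Otherwise there are $\alpha_n\downarrow d/2$ and times $t_n$ at which \eqref{eq:rigid} fails with $C=n$. Choose $s_n\ge t_*$ that maximises $N(s)e^{-|s-t_n|/4}$ up to a factor $2$. Then
\[
N(s)\le2N(s_n)e^{|s-s_n|/4},\qquad N(s_n)\ge\tfrac n2e^{-(s_n-t_*)/4}.
\]
In particular $s_n-t_*\to\infty$. Rescale $\tilde m-m$ so that $s_n$ becomes time $0$, and divide it by $N(s_n)$. The sources are then negligible by \eqref{eq:source}, and Lemma~\ref{lem:liou} applies with $\iota=1$ and $\lambda=(d+1)/4$.

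The limit $f$ is odd in $h$ and invariant under parity. By \eqref{eq:count}, its degree is $1$ or $3$, and $P$ is a non-zero constant. Put $F_t=e^{dt/4}\bar f_t$. If the degree is $1$, then $F_t(\one)$ grows like $e^{dt/2}$, which contradicts the bound $Ce^{|t|/4}$. If the degree is $3$, then $\ell(F_t)=P\,\hat G^{\rm G}_0(0)^4$ is a non-zero constant. This is also impossible:
\begin{itemize}[noitemsep]
\item if $t_n-s_n$ has a finite limit point $v$, then $\ell(F_v)=0$, because \eqref{eq:rigid} fails and $N(t_n)\le 2N(s_n)$;
\item if $t_n-s_n\to\pm\infty$, then $|\ell(F_{\pm v})|\le Ce^{-v/4}$ for $v\ge0$, by the choice of $s_n$.
\end{itemize}
This proves \eqref{eq:rigid}.

Now fix $\alpha$ and put $\ell(t)=\ell(M_t)$. By \eqref{eq:lin} at constant fields and \eqref{eq:rigid}, for $t'\ge t$,
\[
|\dot\ell(t')-\dot\ell(t)|\le C|\ell(t')-\ell(t)|+Ce^{-t/4}.
\]
Suppose that $\ell(t)$ lies strictly between $\liminf\ell$ and $\limsup\ell$. Then $\ell$ returns to this value at a later time with $\dot\ell\ge0$, and at another with $\dot\ell\le0$. Hence $|\dot\ell(t)|\le Ce^{-t/4}$. This bound is integrable, so $\ell$ cannot cross an interval infinitely often. Thus $\ell(t)$ converges, and \eqref{eq:rigid} gives the proposition.
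\end{proof}

From now on $m_t=e^{-\Delta t}M_*\circ S_t$ for $t\in\R$, unless we refer to the lattice. This flow is admissible and solves $\partial_tm=\cG m$ exactly.

\begin{lemma}\label{lem:odd}
Let $\alpha$ be close to $d/2$. Let $f$ be a complex solution of \eqref{eq:lin} with $\tilde m=m$ and $e=0$ that is odd under parity and satisfies $\bar f_t=e^{-\lambda t}f_0$ and $\|f_0\|_*<\infty$. If $\iota=1$ and $\lambda=\Delta-1$, or if $\iota=0$ and $\Re\lambda\le6/5$, then $f=0$.
\end{lemma}

\begin{proof}
Otherwise apply Lemma~\ref{lem:liou} along a sequence $\alpha_n\downarrow d/2$. In both cases the right side of \eqref{eq:count} is smaller than $1+d/4$, so $P$ is constant. But $P$ is odd and non-zero.
\end{proof}

\subsection{Local fields and the scaling limit}

Fix $\alpha>d/2$ close enough to $d/2$ for the results above. A \emph{solution} now means a solution of $\partial_tF=\cG F$. By \eqref{eq:FK}, solutions satisfy $F_t=P_{s,t}F_s$, where $P_{s,t}F(h)=\E F(H_{s,t}(h))$, and $F_s(x,H_s)$ is a martingale as $s$ decreases.

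For $l,l'\in X^*$, applying the two functionals to the kernel $Q_0$ gives
\[
|\E\,l(\tau_x\zeta_0)\,l'(\tau_y\zeta_0)|\le C\|l\|\|l'\|/w(x-y).
\]
Hence the covariation rate of $F_s(x,H_s)$ and $F'_s(y,H_s)$ is bounded by
\begin{equation}\label{eq:cov}
C\,\frac{\|D\bar F_s(S_s\tau_xH_s)\|\,\|D\bar F'_s(S_s\tau_yH_s)\|}{w(e^{-s}(x-y))}.
\end{equation}
Take $F=F'=m$ and $x=y$. The Burkholder--Davis--Gundy inequality shows that $m_s(x,H_{s,t}(0))$ is $O(e^{-\Delta s})$ in every $L^p$. Inserting this in \eqref{eq:SDE} gives
\begin{equation}\label{eq:mom}
\sup_{s\le t}\E\|S_sH_{s,t}(0)\|^p<\infty .
\end{equation}
By Lemma~\ref{lem:H}, $S_sH_{s,t}(0)$ therefore converges in every $L^p$ as $t\to\infty$, at rate $e^{-\Delta(t-s)/2}$. We now write $H_s$ for the limiting process. Its law is invariant under translations, under $O(d)$ and under rescaling.

Let $\cS$ be the class of functions that are smooth on every $X_u$, with all derivatives bounded by constants times $(1+\|S_uh\|)^p$ for a single $p$. By the remark after Lemma~\ref{lem:H}, $P_{s,t}$ preserves $\cS$. Let $V_E$ be the space of complex solutions $(F_t)_{t\in\R}$ in $\cS$ such that $\bar F_t$ is a finite sum of terms $t^je^{-\lambda t}F_{\lambda,j}$ with $\Re\lambda\le E$. We call the elements of $\bigcup_EV_E$ \emph{local fields}. The solution $m$ is a local field, which we denote by $\sigma$. Spatial derivatives of local fields are local fields. Dilations act on solutions by $\overline{(\delta_rF)}_t=\bar F_{t-\log r}$.

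\begin{proposition}\label{prop:spec}
The space $V_E$ has finite dimension. For every solution $F$ in $\cS$ defined for large $t$, there is a unique $\Pi_EF\in V_E$ such that
\[
\|\bar F_t-\overline{(\Pi_EF)}_t\|_{k,p}=o(e^{-Et})\qquad(t\to\infty)
\]
for all $k$ and all large $p$. No non-zero element of $V_{6/5}$ is odd under parity.
\end{proposition}

\begin{proof}
Take $k,p,T$ as in Lemma~\ref{lem:comp} with $\lambda=E$. Let $\mathsf P_t$ be the map $\bar F_0\mapsto\bar F_t$. For $t\ge T$ it is bounded for $\|\cdot\|_{k,p}$, locally uniformly in $t$.

Use the equivalent norm $\sum_j\epsilon^j[f]_j$ with $\epsilon$ small. By Lemma~\ref{lem:comp}, every sequence of unit vectors tending to $0$ pointwise satisfies $\limsup\|\mathsf P_Tf^n\|\le2e^{-(E+1)T}$. Since $X$ is separable, there are then finitely many points such that $\|\mathsf P_Tf\|\le3e^{-(E+1)T}\|f\|$ whenever $f$ vanishes at all of them. The essential spectral radius of an operator is at most its norm on any closed subspace of finite codimension \cite{LS}. So for $\mathsf P_T$ it is smaller than $e^{-ET}$.

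The Riesz projection of $\mathsf P_T$ associated with $\{|z|\ge e^{-ET}\}$ thus has finite rank. The operators $\mathsf P_t$ commute with it and are pointwise continuous in $t$, so they extend to a one-parameter matrix group on its range. This gives the expansion. Its coefficients are determined by the asymptotics, so they do not depend on $k$ and $p$. They are therefore smooth on $X$, and the identity $F_t=P_{s,t}F_s$ with $s$ very negative places them in $\cS$.

To bound the dimension of $V_E$, we show that its elements have a common growth exponent. Let $F\in V_E$. By Lemma~\ref{lem:H} and \eqref{eq:mom}, for some $p$ and all large $s$,
\[
|F_0(h)|\le Ce^{(E+1)s}(1+e^{-\Delta s/2}\|h\|)^p .
\]
Choosing $e^{\Delta s/2}=\|h\|$ gives growth of degree at most $5(E+1)$. Interpolation with derivatives of high order shows that every derivative has growth of degree at most $5(E+1)+1$. Hence $V_E$ embeds in the range of a single Riesz projection. For $E=6/5$ this degree is less than $p_0$, and Lemma~\ref{lem:odd} gives the last claim.
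\end{proof}

For local fields at distinct points, define
\begin{equation}\label{eq:corr}
\Big\la\prod_iO_i(x_i)\Big\ra=\lim_{s\to-\infty}\E\prod_iO_{i,s}(x_i,H_s).
\end{equation}
By It\^o's formula, \eqref{eq:cov} and \eqref{eq:mom}, the derivative in $s$ of the expectation is $O(e^{C|s|}/w(ce^{-s}))$. So the limit exists, locally uniformly in the points. The same holds for derivatives of the fields, so these functions are smooth. They are covariant under translations, $O(d)$ and dilations.

\begin{proof}[Proof of \eqref{eq:main}]
Run \eqref{eq:SDE} for the lattice flow on $[t_*,\infty)$, with the convolution taken over $\Z^d$. Lemma~\ref{lem:H}, \eqref{eq:cov} and \eqref{eq:mom} hold with the same proofs. Let $y_i=\lfloor Lx_i\rfloor$. By \eqref{eq:flow} and monotone convergence,
\[
\Big\la\prod\sigma_{y_i}\Big\ra_{\beta_c}=\lim_{t\to\infty}\Big\la\prod\sigma_{y_i}\Big\ra_{t,0}=\E\Big\la\prod\sigma_{y_i}\Big\ra_{t_*,H_{t_*}} .
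\]
By the covariance bound, the last bracket differs from $\prod m_{t_*}(y_i,H_{t_*})$ by at most $\sum_{i<j}G_{t_*}(y_i-y_j)$. This is exponentially small in $L$.

Multiply by $L^{n\Delta}$. By \eqref{eq:cov}, we may replace $t_*$ by $\log L+s$, with an error that tends to $0$ as $s\to-\infty$, uniformly in $L$. For fixed $s$, we may start the process from $0$ at time $\log L+t$, with an error that tends to $0$ as $t\to\infty$, again uniformly in $L$. For fixed $s$ and $t$, Proposition~\ref{prop:conv} and Gronwall's lemma show that the rescaled process converges to that of the fixed point. This proves \eqref{eq:main}, locally uniformly.

Since $g_4\ge c$, Lemma~\ref{lem:loc}(ii) and the monotonicity of $|u_4|$ show that the critical model satisfies
\[
\sum_{|x_i|\le CR}|u_4(0,x_2,x_3,x_4)|\ge cR^{3d-4\Delta}.
\]
Moreover $|u_4|$ is bounded by the three pairings in Wick's rule, which are locally integrable after rescaling by \eqref{eq:IR}. By dominated convergence, the limiting Ursell function is not zero. In particular the limiting two-point function, which is a multiple of $|x-y|^{-2\Delta}$, is not zero.
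\end{proof}

\subsection{Conformal covariance}

Let $v$ be an infinitesimal M\"obius transformation. Put
\[
\nu=\operatorname{div}v/d,\qquad\bar\nu(x,y)=\tfrac12(\nu(x)+\nu(y)),\qquad\mathsf Ah=v\cdot\nabla h+(d-\Delta)\nu h .
\]
The transpose of $\mathsf A$ is $\mathsf A^T=-(v\cdot\nabla+\Delta\nu)$. We have $(v(x)-v(y))\cdot(x-y)=\bar\nu(x,y)|x-y|^2$, and therefore, as kernels,
\begin{equation}\label{eq:kill}
\mathsf AQ_t+Q_t\mathsf A^T=-\bar\nu\,\partial_tQ_t .
\end{equation}
For a symmetric kernel $p$, write $\cG^p=\frac12p^{ab}\partial_a\partial_b+p^{ab}m_b\partial_a$. Here the indices are points of $\R^d$, repeated indices are integrated, $\partial_a$ is the derivative in $h(a)$, and $m_b=m_t(b,h)$. For $p=\bar\nu Q_t$, the second-order term applied to $f$ means $\frac12\E D^2f[\nu\zeta_t,\zeta_t]$. Define, on $\cS$,
\[
\cW^v_tf=-Df[\mathsf Ah]+\cG^{\bar\nu Q_t}f,\qquad U^v_t=-\mathsf A^Tm_t+\cW_t^vm_t .
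\]
In the second formula, $\mathsf A^T$ acts on the variable $x$ of $m_t(x,h)$ and $\cW^v_t$ acts on $h$.

\begin{lemma}\label{lem:ward}
We have $U^v=0$, the operator $\cW^v$ maps solutions to solutions, and $\E\,\cW^v_sF(H_s)=0$ for all $F\in\cS$ and all homogeneous quadratic $v$.
\end{lemma}

\begin{proof}
The kernel $\partial_am_b$ is symmetric, being a limit of covariances. Using this and $\partial_tm=\cG m$, the product rule gives
\begin{align*}
[\partial_t-\cG,\cG^p]&=\cG^{\partial_tp}+Q^{ab}(\cG^pm_b)\partial_a,\\
[\cG,(\mathsf Ah)^a\partial_a]&=\cG^{\mathsf AQ+Q\mathsf A^T}-Q^{ab}\big((\mathsf A^Tm)_b+Dm_b[\mathsf Ah]\big)\partial_a .
\end{align*}
The symmetry is used to cancel the term $(Q^{cd}p^{ab}-p^{cd}Q^{ab})(\partial_dm_b)\partial_a\partial_c$ in the first line. Add the two lines with $p=\bar\nu Q$ and use \eqref{eq:kill}. We get
\begin{equation}\label{eq:comm}
[\partial_t-\cG,\cW^v]f=Df[Q_t*U^v_t].
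\end{equation}
Taking $f=m_t(x,\cdot)$ gives $(\partial_t-\cG)U^v=Dm[Q*U^v]$.

If $v$ is affine, then $U^v=0$: this is the invariance of the fixed point under translations, rotations and dilations. Let $v$ be homogeneous quadratic. Then $v(x+\cdot)-v$ is affine, so $U^v_t(x,h)=U^v_t(0,\tau_xh)$. Thus $U^v_t(0,\cdot)$ solves \eqref{eq:lin} with $\iota=1$. It is odd under parity, and it scales with $\lambda=\Delta-1$. By Lemma~\ref{lem:odd} it vanishes. The second claim now follows from \eqref{eq:comm}.

Put $F_t=P_{s,t}F$. Since $m_t(\cdot,0)=0$,
\[
\E\,\cW^v_sF(H_{s,t}(0))=\cW^v_tF_t(0)=\tfrac12e^t\,\E D^2\bar F_t(0)[\nu\zeta_0,\zeta_0].
\]
As $\nu$ is odd, only the parity-odd part of $F_t$ contributes. By Proposition~\ref{prop:spec}, this part is $o(e^{-6t/5})$. Let $t\to\infty$.
\end{proof}

If $O$ is a local field, then so is $v\cdot O:=-\cW^vO$. For affine $v$, this is the infinitesimal action of translations, rotations and dilations. For homogeneous quadratic $v$, the identity $U^v=0$ says that $v\cdot\sigma=0$.

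Apply Lemma~\ref{lem:ward} to the product in \eqref{eq:corr}. The operator $\cW^v_s$ obeys Leibniz's rule up to cross terms, and these vanish as $s\to-\infty$ by the estimate that gave \eqref{eq:cov}. Together with the covariance of \eqref{eq:corr} under affine conformal maps, this gives for every $v$
\begin{equation}\label{eq:ward}
\sum_i\Big\la\big(v(x_i+\cdot)\cdot O_i\big)(x_i)\prod_{j\ne i}O_j(x_j)\Big\ra=0 .
\end{equation}

Suppose that, inside the correlation functions considered, each $O_i$ has a definite dimension and $v\cdot O_i=0$ for homogeneous quadratic $v$. Then \eqref{eq:ward} says that the transformed correlation function in \ref{C1} is locally constant in $g$. The maps with a pole at a given point have codimension $d\ge2$ in the M\"obius group, so removing them does not disconnect its identity component. Together with reflections, this proves \ref{C1} for such fields, and in particular for $\sigma$.

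\subsection{Discrete spectrum and operator product expansion}

A product $F=\prod_iO_i(x_i)$ of local fields at distinct points defines a solution in $\cS$ by
\[
F_t=\lim_{s\to-\infty}P_{s,t}\prod_iO_{i,s}(x_i,\cdot).
\]
Indeed, the derivative in $s$ is $-P_{s,t}$ applied to the covariation terms. In each norm $\|\cdot\|_{k,p}$ with $p$ large, Lemma~\ref{lem:H} bounds it by $e^{C|s|}w(e^{-t})^C/w(ce^{-s})$ for $s\le t\le0$. In particular
\begin{equation}\label{eq:fused}
\|\bar F_t\|_{1,p}\le C\exp(Ce^{-t/2})\qquad(t\le0).
\end{equation}
Thus $\Pi_EF$ is defined for linear combinations $F$ of such products, and $\Pi_E$ commutes with dilations. We write $F(y)$ for the translate of $F$ by $y$.

\begin{lemma}\label{lem:fuse}
Let $F_1,\dots,F_n$ be such combinations, with $\Pi_EF_i=0$. Let $y_1,\dots,y_n$ be distinct, and let $Y$ be a product of local fields at other points. Then, as $r\to0$,
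\[
\Big\la Y\prod_i(\delta_rF_i)(y_i)\Big\ra=O(r^{nE}).
\]
\end{lemma}

\begin{proof}
Consider the martingales $(\delta_rF_i)_t(y_i,H_t)$, together with those of the factors of $Y$. As $t\to-\infty$, the expectation of their product tends to the correlation in question. This is because each $F_{i,t}(H_t)$ differs from the corresponding combination of products by less than any power of $R$, in every $L^p$.

For $r\le R\le1$, the rescaled norm of $(\delta_rF_i)_t$ is at most $C(r/R)^E$. At $t=0$ the expectation is therefore $O(r^{nE})$. By \eqref{eq:cov}, the scales $r\le R\le1$ contribute at most
\[
Cr^{nE}\int_0^1R^{-C}e^{-c/\sqrt R}\,\frac{dR}{R}=O(r^{nE}).
\]
By \eqref{eq:fused}, the scales $R\le r$ contribute at most $C\int_0^rR^{-C}e^{(C\sqrt r-c)/\sqrt R}\,dR$, which is smaller than any power of $r$.
\end{proof}

\medbreak\noindent\textbf{The fields generated by the spin.} Let $\cA$ be the real span of products of $\sigma$ and its derivatives at distinct points, including the empty product. For $F\in\cA$ and real $\lambda$, let $O^F_\lambda$ be the component of $\Pi_EF$ with exponent $\lambda$; it does not depend on $E\ge\lambda$. Let $\cV$ be the real span of these components. It is stable under derivatives, dilations and $O(d)$.

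Fields in $\cV$ can be approximated by spins. Let $O\in\cV$, and write $\delta_r^{-1}O=\sum_ac_a(r)O_a$, with finitely many $O_a\in\cV$ and $|c_a(r)|\le Cr^{-M}$. Take $E>M$ large. The space $\Pi_E\cA$ is invariant under dilations, so it contains the components of its elements. Hence $O_a=\Pi_EF_a$ for some $F_a\in\cA$. Put $F^{(r)}=\sum_ac_a(r)\delta_rF_a$. Then
\[
F^{(r)}-O=\sum_ac_a(r)\,\delta_r(F_a-O_a),\qquad\Pi_E(F_a-O_a)=0 .
\]
Lemma~\ref{lem:fuse} gives the following.
\begin{enumerate}[label=($*$)]
\item If any number of fields of $\cV$ in a correlation function are replaced simultaneously by their approximations $F^{(r)}$, the correlation function changes by $o(1)$ as $r\to0$.
\end{enumerate}
The spin correlations inherit reflection positivity in hyperplanes from the lattice, and by ($*$) so do all correlations of fields in $\cV$. Call a local field \emph{null} if its correlations with products of spins vanish. By ($*$), its correlations with products of fields in $\cV$ then vanish too. From now on we work modulo null fields.

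\medbreak\noindent\textbf{The spectrum.} Let $\theta$ be the inversion in the unit sphere. By \ref{C1} for $\sigma$, the form $\la F\,\theta F'\ra$ is non-negative on the elements of $\cA$ that are supported in the punctured open unit ball. Let $\cH$ be the resulting Hilbert space, and let $[F]$ be the class of $F$.

The maps $\delta_r$, $r\le1$, are symmetric for this form. For products of spins, which span a dense subspace, $\la\delta_rF\,\theta F\ra$ is continuous in $r$ and bounded as $r\to0$, by the bound by Wick's rule. By the usual iterated Cauchy--Schwarz argument, $[\delta_rF]=r^{\mathsf D}[F]$ for a self-adjoint operator $\mathsf D\ge0$.

If $\Pi_EF=0$, then Lemma~\ref{lem:fuse} gives $([F],r^{\mathsf D}[F])=O(r^E)$, and so $\one_{\mathsf D<E}[F]=0$. The projection $\one_{\mathsf D<E}$ thus vanishes on a subspace of codimension at most $\dim V_E$ of a dense subspace. Therefore
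\begin{equation}\label{eq:rank}
\operatorname{rank}\one_{\mathsf D<E}\le\dim V_E<\infty .
\end{equation}
So $\cH$ is the orthogonal sum of finite-dimensional eigenspaces $\cH_\lambda$, indexed by a discrete set. Let $\one_\lambda$ be the corresponding projections. By Lemma~\ref{lem:fuse} again,
\[
\sum_\lambda r^\lambda([F'],\one_\lambda[F])=\la(\delta_r\Pi_EF)(0)\,\theta F'\ra+O(r^E).
\]
Comparing the terms of the two sides, we get for all $r>0$
\begin{equation}\label{eq:state}
\la(\delta_rO^F_\lambda)(0)\,\theta F'\ra=r^\lambda([F'],\one_\lambda[F]).
\end{equation}
Any product of spins away from $0$ can be dilated to lie outside the unit ball. Hence $O^F_\lambda$ has dimension exactly $\lambda$, and it is null if and only if $\one_\lambda[F]=0$. The map $O^F_\lambda\mapsto\one_\lambda[F]$ thus identifies the fields of dimension $\lambda$ with $\cH_\lambda$. It commutes with the action of $O(d)$, which is orthogonal on $\cH$.

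\medbreak\noindent\textbf{Primary fields.} For $F\in\cA$, let $\partial_\mu F$ be its derivative under a common translation of all the points. The inversion conjugates translations to the homogeneous quadratic vector fields $v$. By \eqref{eq:ward} and \eqref{eq:state}, a field $O$ of dimension $\lambda$ therefore has $v\cdot O$ null for all such $v$ if and only if its vector is orthogonal to every $[\partial_\mu F]$. Call such fields primary.

The vector $\one_\lambda[\partial_\mu F]$ corresponds to the field $\partial_\mu O^F_{\lambda-1}$. So every field of dimension $\lambda$ is the sum of a primary field and of derivatives of fields of dimension $\lambda-1$. By induction, the primary fields and their derivatives span $\cV$. Decompose the primary fields of each dimension under $O(d)$, taking $\sigma$ as one of the summands.

Property \ref{C1} now follows from \eqref{eq:ward}, as explained there. Property \ref{C2} holds for hyperplanes, and hence for spheres by \ref{C1}. Property \ref{C3} is \eqref{eq:rank}.

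\medbreak\noindent\textbf{Convergence of the expansion.} Let $Y$ be an insertion in an open half-space. By ($*$), it is a limit of elements of $\cA$ in the norm given by reflection positivity. Transport this statement to the unit ball by a M\"obius map. Every insertion $Y$ in the open ball then defines a vector $[Y]\in\cH$, and
\[
\la Y\,Y'\ra=([\theta Y'],[Y])
\]
for every insertion $Y'$ outside the closed ball. By \eqref{eq:state}, $[O^F_\lambda(0)]=\one_\lambda[F]$. Let $O^Y_\lambda$ be the field that corresponds to $\one_\lambda[Y]\in\cH_\lambda$. Then
\[
\la Y\,Y'\ra=\sum_\lambda([\theta Y'],\one_\lambda[Y])=\sum_\lambda\la O^Y_\lambda(0)\,Y'\ra ,
\]
and the series converges absolutely by the Cauchy--Schwarz inequality. Translations and dilations give \ref{C4} for every ball. The proof of Theorem~\ref{thm:main} is complete.\qed

\end{document}
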